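\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\z}{\mathcal Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\n}{\mathfrak n}
\newcommand{\uu}{\mathfrak u}
\newcommand{\ch}{{\rm ch}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\bmu}{{\boldsymbol\mu}}

\begin{document}
\title[Fusion products and the Feigin--Loktev conjecture]{Fusion products, cotangent bundles of $GL_N$ flag manifolds and the Feigin--Loktev conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kedem described the fusion product of symmetric power $\sl_n$-modules in terms of the Garsia--Procesi ring. We extend this to all sequences of irreducible modules whose Young diagrams, placed side by side, form a Young diagram. The fusion product is then independent of the evaluation points, and its graded multiplicities are the generalized Kostka polynomials of Shimozono and Weyman. Arbitrarily many factors may be non-rectangular as $n$ grows. We also show that the independence conjectured by Feigin and Loktev is false for general irreducible modules. A fusion product of five irreducible $\sl_4$-modules can vary continuously with the points, and for eleven factors even the graded character can depend on them.
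\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra and let $\bmu=(\mu^{(1)},\dots,\mu^{(m)})$ be a sequence of dominant weights. Given distinct complex numbers $\z=(z_1,\dots,z_m)$, Feigin and Loktev \cite{FL} make the tensor product of the irreducible modules $\pi_{\mu^{(i)}}$ into a graded $\g[t]$-module $\F^*_\bmu(\z)$, called the graded tensor product or fusion product. Its decomposition under $\g$,
\begin{equation}\label{decom}
\F^*_\bmu(\z)\simeq\bigoplus_\lambda \pi_\lambda\otimes\mathcal M_{\lambda,\bmu}(\z),
\end{equation}
gives $q$-analogues of the tensor product multiplicities. They conjectured that the module does not depend on $\z$ and that fusion is associative \cite[Conjecture 1.8]{FL}, and they expected the $q$-analogues to be generalized Kostka polynomials.

For symmetric powers of the vector representation $\pi$ of $\sl_n$, of degrees $\mu=(\mu_1,\dots,\mu_m)\vdash N$, Kedem \cite{Ke} identified the fusion product with $(\pi^{\otimes N}\otimes R_\mu)^{S_N}$. Here $R_\mu$ is the ring studied by Garsia and Procesi \cite{GP}. The graded multiplicities are therefore the Kostka polynomials $\widetilde K_{\lambda,\mu}(q)$.

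The character formula was later extended to rectangular diagrams \cite{AKS}, and then to Kirillov--Reshetikhin modules of all types \cite{AK,DK}, for which defining relations are also known \cite{Na}. Another line of work treats Weyl and Demazure modules \cite{CL,FoL,CSVW,Du}. For irreducible $\sl_n$-modules, Dumanski's theorem \cite{Du} allows one non-rectangular factor, provided it is no wider than any of the rectangles. The general conjecture is recorded as open in the recent paper \cite[\S2.1]{KM}.

In this paper we first extend Kedem's theorem to \emph{ordered} sequences: those in which every column of $\mu^{(i)}$ is at least as long as every column of $\mu^{(i+1)}$. Up to the order of the factors, these include all sequences of rectangles. They also include an arbitrary diagram followed by arbitrary symmetric powers, and sequences with several non-rectangular diagrams. Theorem \ref{main} is an isomorphism of graded $\sl_n[t]$-modules
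$$
\F^*_\bmu(\z)\simeq\bigl(\Lambda(\C^n\otimes\C^N)\otimes R_{\gamma,\eta}\bigr)^{GL_N},
$$
where $N$ is the total number of columns, and $R_{\gamma,\eta}$ is the space of sections of a vector bundle on the cotangent bundle of a partial flag manifold. The graded multiplicities are the polynomials of Shimozono and Weyman \cite{ShW}. We follow the plan of \cite{Ke}, with skew Howe duality in place of Schur--Weyl duality, and theorems of Broer \cite{Br} and Kato \cite{Ka} in place of \cite{GP}.

We then show that some hypothesis on $\bmu$ is necessary, because the Feigin--Loktev conjecture is false. For $\sl_4$ and the highest weights
$$
\omega_1,\qquad \omega_3,\qquad 4\omega_1+\omega_2,\qquad \omega_2+4\omega_3,\qquad 4(\omega_1+\omega_2+\omega_3),
$$
the isomorphism class of the fusion product determines $(z_1,\dots,z_4)$ up to an affine transformation (Theorem \ref{moduli}). The first four weights can be arranged into an ordered sequence, so one additional factor is enough to destroy the independence. A similar product with eleven factors has a graded character which depends on $\z$ (Theorem \ref{jump}). In both examples the cyclic vectors are the highest weight vectors, and the proofs are elementary.

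Section 2 fixes the definitions, and Section 3 collects what we need about $R_{\gamma,\eta}$. Ordered sequences are treated in Section 4. Section 5 describes the effect of factors with large highest weight, and Section 6 applies this to the counterexamples. The last two sections do not use Sections 3 and 4.

\section{The graded tensor product}

Write $\g=\n_-\oplus\mathfrak h\oplus\n_+$, with simple roots $\alpha_j$, coroots $h_j$ and fundamental weights $\omega_j$. The algebra $U=U(\g[t])$ is graded by degree in $t$, with components $U^{(d)}$. On the evaluation module $\pi_\mu[z]$, the element $x\otimes f(t)$ acts as $f(z)x$.

The numbers $z_1,\dots,z_m$ are always assumed distinct. Then
$$
V_\bmu(\z)=\pi_{\mu^{(1)}}[z_1]\otimes\cdots\otimes\pi_{\mu^{(m)}}[z_m]
$$
is generated by the product $\mathbf v=v_1\otimes\cdots\otimes v_m$ of the highest weight vectors \cite{FL}. It is filtered by the subspaces
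$$
\F^{(\le d)}=U^{(\le d)}\mathbf v=U^{(\le d)}(\n_-[t])\,\mathbf v .
$$

\begin{defn}
The graded tensor product is the graded $\g[t]$-module $\F^*_\bmu(\z)=\bigoplus_{d\geq0}\F^{(\le d)}/\F^{(\le d-1)}$.
\end{defn}

Thus $\F^*_\bmu(\z)=U/I(\z)$, where $I(\z)$ is the homogeneous left ideal given by
\begin{equation}\label{ideal}
I(\z)\cap U^{(d)}=\{u\in U^{(d)}:\ u\mathbf v\in\F^{(\le d-1)}\}.
\end{equation}
The cyclic vector spans the weight space of weight $\sum_i\mu^{(i)}$, so an isomorphism must preserve it up to a scalar. Hence we have

\begin{lem}\label{ann}
$\F^*_\bmu(\z)\simeq\F^*_\bmu(\z')$ as $\g[t]$-modules if and only if $I(\z)=I(\z')$.
\end{lem}

For $\sl_n$ we label highest weights by partitions, a column of length $j$ contributing $\omega_j$. The conjugate of $\lambda$ is denoted by $\lambda'$.

\begin{defn}
A sequence $\bmu$ of non-empty partitions with fewer than $n$ rows is \emph{ordered} if the concatenation
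$$
\gamma=\bigl((\mu^{(1)})',\dots,(\mu^{(m)})'\bigr)
$$
is weakly decreasing. In this case we let $\eta_i$ be the number of columns of $\mu^{(i)}$, and put $\eta=(\eta_1,\dots,\eta_m)$ and $N=\sum_i\eta_i$.
\end{defn}

Permuting the factors together with their points does not change the fusion product. Our results on ordered sequences therefore apply to their rearrangements too.

\section{Line bundles and the generalized Kostka polynomials}

Let $G=GL_N$ and let $B$ be the subgroup of upper triangular matrices. Denote by $W_\kappa$ the irreducible $G$-module with highest weight $\kappa$, and by $w_\kappa$ its highest weight vector. For a composition $\eta$ of $N$, let $\uu_\eta\subset\gl_N$ be the space of strictly block upper triangular matrices with block sizes $\eta_i$.

Let $\gamma$ be a partition with at most $N$ parts, regarded as a character of $B$. Let $\mathcal O(\gamma)$ be the line bundle on $G/B$ with fiber $\C_{-\gamma}$. We pull it back to $G\times^B\uu_\eta$ and define
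$$
R_{\gamma,\eta}=H^0\bigl(G\times^B\uu_\eta,\mathcal O(\gamma)\bigr).
$$
Explicitly, this is the space of regular functions $F$ on $G\times\uu_\eta$ such that $F(gb,b^{-1}Xb)=\gamma(b)F(g,X)$ for $b\in B$. It is graded by degree in $X$, and $G$ acts by left translation. (Pushing forward to the cotangent bundle of the partial flag manifold of type $\eta$ gives the description in the introduction.)

We use two known results.

\begin{thm}[Broer {\cite[Proposition 2.6]{Br}}]\label{broer}
For $\eta=(1^N)$, the map
\begin{equation}\label{gen}
\C[\gl_N]\otimes W_\gamma^*\to R_{\gamma,\eta},\qquad h\otimes\xi\mapsto h(gXg^{-1})\,\xi(gw_\gamma),
\end{equation}
is surjective.
\end{thm}

\begin{thm}[Kato {\cite[Introduction and \S5]{Ka}}]\label{kato}
Let $\uu$ be a $B$-stable subspace of $\uu_{(1^N)}$, and let $\gamma$ be a partition with at most $N$ parts. Then $H^i(G\times^B\uu,\mathcal O(\gamma))=0$ for $i>0$, and the restriction map $R_{\gamma,(1^N)}\to H^0(G\times^B\uu,\mathcal O(\gamma))$ is surjective.
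\end{thm}

Together they show that (\ref{gen}) is surjective for every $\eta$.

Let $W$ be a finite-dimensional $G$-module. Setting $g=1$ identifies $(W\otimes R_{\gamma,\eta})^G$ with the space of polynomial maps $p:\uu_\eta\to W$ such that
\begin{equation}\label{semi}
b\,p(b^{-1}Xb)=\gamma(b)\,p(X),\qquad b\in B.
\end{equation}
We write $M_{\kappa,\gamma,\eta}=(W_\kappa\otimes R_{\gamma,\eta})^G$. By a \emph{covariant} we mean a $G$-equivariant polynomial map from $\gl_N$ to a $G$-module. Tensoring (\ref{gen}) with $W_\kappa$ and taking invariants preserves surjectivity, so we obtain

\begin{lem}\label{cov}
Every element of $M_{\kappa,\gamma,\eta}$ of degree $d$ has the form $X\mapsto\phi(X)w_\gamma$, where $\phi:\gl_N\to{\rm Hom}(W_\gamma,W_\kappa)$ is a homogeneous covariant of degree $d$.
\end{lem}

Let $P_\eta(\beta;q)$ be the coefficient of $e^\beta$ in $\prod_\alpha(1-qe^\alpha)^{-1}$, where $\alpha$ runs over the roots of $\uu_\eta$. With $\rho=(N-1,\dots,1,0)$, the generalized Kostka polynomial of \cite{ShW} is
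\begin{equation}\label{kostka}
K_{\kappa,\gamma,\eta}(q)=\sum_{\sigma\in S_N}{\rm sign}(\sigma)\,P_\eta\bigl(\sigma(\kappa+\rho)-\gamma-\rho;\,q\bigr).
\end{equation}
At $q=1$ this is Kostant's formula for branching from $G$ to $\prod_iGL_{\eta_i}$. So if $\gamma$ is cut into consecutive pieces $\gamma^{(i)}$ of lengths $\eta_i$, then $K_{\kappa,\gamma,\eta}(1)$ is the coefficient of the Schur function $s_\kappa$ in $\prod_i s_{\gamma^{(i)}}$ (see \cite{ShW}).

The degree $d$ part of $R_{\gamma,\eta}$ is the space of sections of the bundle on $G/B$ with fiber $S^d(\uu_\eta^*)\otimes\C_{-\gamma}$. This bundle has no higher cohomology, by Theorem \ref{kato}. It is filtered by line bundles $\mathcal O(\gamma+\beta)$, one for each multiset of $d$ roots of $\uu_\eta$, with $\beta$ the sum of the multiset. Computing the Euler characteristic by Bott's theorem gives
\begin{equation}\label{chM}
\ch_q M_{\kappa,\gamma,\eta}=K_{\kappa,\gamma,\eta}(q).
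\end{equation}

\section{The wedge space and ordered products of $\sl_n$-modules}

In this section $\g=\sl_n$ and $\bmu$ is ordered, with $\gamma,\eta,N$ as in Section 2. Let $H=\C^n\otimes\C^N$, with standard basis $x_{pa}$ ($1\le p\le n$, $1\le a\le N$), and let $\Lambda$ be its exterior algebra. Skew Howe duality \cite{Ho} is the decomposition
\begin{equation}\label{howe}
\Lambda\simeq\bigoplus_{\ell(\lambda)\le n,\ \lambda_1\le N}\pi_\lambda\otimes W_{\lambda'}
\end{equation}
under $GL_n\times G$. Since $\gamma$ is a partition, the vector
$$
\Omega=\bigwedge_{a=1}^N\ \bigwedge_{p=1}^{\gamma_a}x_{pa}
$$
is a highest weight vector for both groups. We may write $\Omega=v_{\gamma'}\otimes w_\gamma$ in (\ref{howe}), with $v_{\gamma'}$ the highest weight vector of $\pi_{\gamma'}$.

Each matrix $X\in\gl_N$ defines a representation $\tau_X$ of $\gl_n[t]$ on $\Lambda$. In it, $x\otimes t^k$ acts as the derivation extending $x\otimes X^k\in{\rm End}\,H$. Clearly
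\begin{equation}\label{equiv}
\tau_{gXg^{-1}}(u)=g\,\tau_X(u)\,g^{-1},\qquad g\in G .
\end{equation}
If $u$ is homogeneous of degree $d$ in $t$, then $\tau_X(u)$ is homogeneous of degree $d$ in $X$.

Consider the graded space
$$
\mathcal G_\bmu=(\Lambda\otimes R_{\gamma,\eta})^G\simeq\bigoplus_{\ell(\lambda)\le n,\ \lambda_1\le N}\pi_\lambda\otimes M_{\lambda',\gamma,\eta}.
$$
It consists of the polynomial maps $p:\uu_\eta\to\Lambda$ satisfying (\ref{semi}), and it contains the constant map $\Omega$. By (\ref{equiv}), the formula $(up)(X)=\tau_X(u)p(X)$ makes it a graded $\sl_n[t]$-module. To see that $\Omega$ generates it, we need the covariants with values in ${\rm End}\,\Lambda$.

\begin{lem}\label{fft}
Let $\Phi:\gl_N\to{\rm End}\,\Lambda$ be a homogeneous covariant of degree $d$. There is an element $u\in U(\gl_n[t])$ of degree $d$ such that $\Phi(X)=\tau_X(u)$ for all nilpotent $X$.
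\end{lem}

\begin{proof}
For a basis vector $x$ of $H$, let $\psi_x$ be exterior multiplication by $x$, and let $\psi_x^*$ be the corresponding contraction. For $A_1,\dots,A_r\in{\rm End}\,H$ put
$$
\langle A_1,\dots,A_r\rangle=\sum\ \prod_{j=1}^r(A_j)_{x_jy_j}\ \psi_{x_1}\cdots\psi_{x_r}\psi^*_{y_r}\cdots\psi^*_{y_1},
$$
where the sum is over all basis vectors $x_j,y_j$.

Products with all $\psi$ to the left of all $\psi^*$ span ${\rm End}\,\Lambda$. This gives a $G$-equivariant surjection $\bigoplus_{r,s}H^{\otimes r}\otimes(H^*)^{\otimes s}\to{\rm End}\,\Lambda$, and $\Phi$ lifts through it by complete reducibility. By the first fundamental theorem of invariant theory for $G$, the lift is a linear combination of complete contractions of the $\C^N$-indices. So $\Phi$ is a linear combination of the covariants
\begin{equation}\label{normal}
\langle a_1\otimes X^{k_1},\dots,a_r\otimes X^{k_r}\rangle,\qquad a_j\in\gl_n,
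\end{equation}
with coefficients which are polynomials in the traces ${\rm tr}\,X^k$, $k>0$. These traces vanish for nilpotent $X$. It is therefore enough to treat (\ref{normal}) with $\sum_jk_j=d$.

We have $\langle a\otimes X^k\rangle=\tau_X(a\otimes t^k)$, and the anticommutation relations give
$$
\langle A_0,A_1,\dots,A_r\rangle=\langle A_0\rangle\langle A_1,\dots,A_r\rangle-\sum_{j=1}^r\langle A_1,\dots,A_0A_j,\dots,A_r\rangle .
$$
All terms have the same degree in $X$, so induction on $r$ completes the proof.
\end{proof}

\begin{lem}\label{cyclic}
The $\sl_n[t]$-module $\mathcal G_\bmu$ is generated by $\Omega$.
\end{lem}

\begin{proof}
By Lemma \ref{cov}, $\mathcal G_\bmu$ is spanned by maps $p(X)=y\otimes\phi(X)w_\gamma$, where $y\in\pi_\lambda$ and $\phi$ is a homogeneous covariant with values in ${\rm Hom}(W_\gamma,W_{\lambda'})$. Choose a linear map $T:\pi_{\gamma'}\to\pi_\lambda$ with $Tv_{\gamma'}=y$. Let $\Phi(X)$ equal $T\otimes\phi(X)$ on $\pi_{\gamma'}\otimes W_\gamma$, and zero on the other summands of (\ref{howe}). Then $\Phi$ is a covariant. By Lemma \ref{fft}, there is $u\in U(\gl_n[t])$ with
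$$
p(X)=\Phi(X)\Omega=\tau_X(u)\Omega,\qquad X\in\uu_\eta .
$$
The central element ${\rm id}\otimes t^k$ kills $\Omega$ for $k>0$, because $X^k$ is strictly upper triangular. For $k=0$ it acts on $\Omega$ by a scalar. So $u$ may be taken in $U(\sl_n[t])$.
\end{proof}

We now compare $\mathcal G_\bmu$ with the fusion product. The idea of passing from a semisimple orbit to nilpotent matrices by taking top terms is familiar from the work of Kostant and Brylinski (see \cite{Bry}).

\begin{lem}\label{onto}
For every $\z$, the ideal $I(\z)$ annihilates $\Omega\in\mathcal G_\bmu$.
\end{lem}

\begin{proof}
Let $Z$ be the diagonal matrix whose $i$-th block, of size $\eta_i$, is the scalar $z_i$. Under $\tau_Z$, the space $\Lambda$ is the tensor product of the evaluation modules $\Lambda(\C^n\otimes\C^{\eta_i})[z_i]$. The vector $\Omega$ is a product of highest weight vectors of weights $\mu^{(i)}$. It therefore generates a copy of $V_\bmu(\z)$, with $\Omega$ corresponding to $\mathbf v$.

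Let $u\in I(\z)\cap U^{(d)}$. By (\ref{ideal}) there is $u'\in U^{(\le d-1)}$ with $\tau_Z(u+u')\Omega=0$. Let $X\in\uu_\eta$. Since the $z_i$ are distinct, $Z+X=gZg^{-1}$ for some upper unitriangular matrix $g$. Such a matrix fixes $\Omega$, so (\ref{equiv}) gives
$$
\tau_{Z+X}(u+u')\,\Omega=0\qquad\text{for all }X\in\uu_\eta .
$$
The left side is a polynomial in $X$, and its component of degree $d$ is $\tau_X(u)\Omega$. Hence $\tau_X(u)\Omega=0$.
\end{proof}

Lemmas \ref{cyclic} and \ref{onto} give a surjection $\F^*_\bmu(\z)\to\mathcal G_\bmu$ of graded modules. It remains to compare dimensions. By (\ref{chM}), $\dim M_{\lambda',\gamma,\eta}$ is the coefficient of $s_{\lambda'}$ in $\prod_is_{(\mu^{(i)})'}$. This equals the coefficient of $s_\lambda$ in $\prod_is_{\mu^{(i)}}$, and every $\lambda$ occurring in the latter product has $\lambda_1\le N$. Thus $\dim\mathcal G_\bmu=\prod_i\dim\pi_{\mu^{(i)}}$, and the surjection is an isomorphism. We have proved

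\begin{thm}\label{main}
Let $\bmu$ be ordered. For all distinct $z_1,\dots,z_m$,
$$
\F^*_\bmu(\z)\simeq\bigl(\Lambda(\C^n\otimes\C^N)\otimes R_{\gamma,\eta}\bigr)^{GL_N}
$$
as graded $\sl_n[t]$-modules. In particular, the fusion product does not depend on $\z$, and its multiplicity spaces are $\mathcal M_{\lambda,\bmu}(\z)\simeq M_{\lambda',\gamma,\eta}$.
\end{thm}

\begin{cor}
If $\bmu$ is ordered, then
$$
\ch_q\F^*_\bmu(\z)=\sum_{\lambda}K_{\lambda',\gamma,\eta}(q)\ \ch\,\pi_\lambda ,
$$
where $K_{\lambda',\gamma,\eta}(q)$ is given by (\ref{kostka}), and $\lambda$ runs over the partitions of $|\gamma|$ with $\ell(\lambda)\le n$ and $\lambda_1\le N$.
\end{cor}

\begin{rem}
Symmetric powers correspond to $\gamma=(1^N)$ and $\eta=\mu$. In that case $K_{\lambda',\gamma,\eta}(q)=\widetilde K_{\lambda,\mu}(q)$ (see \cite{ShW}), and the corollary is the main theorem of \cite{Ke}.
\end{rem}

\section{Factors with large highest weight}

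Let $\g$ again be any simple Lie algebra, with root vectors $f_\alpha\in\n_-$ for $\alpha>0$. A factor with large highest weight is known to relate the fusion filtration to the PBW filtration \cite{Fo}. We need a version of this in which a highest weight may be large at only some of the nodes.

A vector has \emph{depth} $\beta$ if its weight is the highest weight minus $\beta$. An element of $U(\n_-[t])$ has depth $\beta$ if its weight is $-\beta$. A subscript $\beta$ denotes the subspace of depth $\beta$.

Fix $\beta=\sum_jb_j\alpha_j$. For each $i$, fix a set $J_i$ of nodes such that
\begin{equation}\label{large}
\mu^{(i)}(h_j)\ge b_j\qquad\text{for all }j\in J_i .
\end{equation}
Say that a positive root \emph{meets} $J_i$ if it involves some $\alpha_j$ with $j\in J_i$. Let $\n_i$ be the subalgebra spanned by the $f_\alpha$ such that $\alpha$ does not meet $J_i$. Define
$$
Y_i=U(\n_i)v_i,\qquad Y=Y_1\otimes\cdots\otimes Y_m,\qquad Q_\alpha(t)=\prod_{i:\ \alpha\text{ meets }J_i}(t-z_i),
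$$
and put $d_\alpha=\deg Q_\alpha$. The elements
$$
f_\alpha(a)=f_\alpha\otimes t^aQ_\alpha(t),\qquad a\ge0,
$$
preserve $Y$, since their value at $z_i$ lies in $\n_i$. Give $f_\alpha(a)$ the degree $a+d_\alpha$. Let $Y^{(\le d)}$ be the span of the vectors obtained from $\mathbf v$ by products of these elements of total degree at most $d$.

Finally, let $C=\bigoplus_l C^{(l)}$ be the span of the ordered monomials in the elements $f_\alpha\otimes t^a$ with $a<d_\alpha$, graded by degree in $t$. The spaces $C$ and $Y$ do not depend on $\z$.

\begin{lem}\label{reduce}
The action map $(C\otimes Y)_\beta\to V_\bmu(\z)_\beta$ is bijective, and under it
\begin{equation}\label{split}
\F^{(\le d)}_\beta\simeq\bigoplus_{l\ge0}\bigl(C^{(l)}\otimes Y^{(\le d-l)}\bigr)_\beta .
\end{equation}
In particular, $\F^{(\le d)}\cap Y_\beta=Y^{(\le d)}_\beta$.
\end{lem}

\begin{proof}
As a $U(\n_-)$-module, $\pi_{\mu^{(i)}}$ is defined by the relations
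$$
f_{\alpha_j}^{\,\mu^{(i)}(h_j)+1}v_i=0 .
$$
The space $Y_i$ is an irreducible module for a Levi subalgebra. As a $U(\n_i)$-module, it is defined by the same relations for $j\notin J_i$. So the kernel of the surjection $U(\n_-)\otimes_{U(\n_i)}Y_i\to\pi_{\mu^{(i)}}$ is generated by the relations with $j\in J_i$. By (\ref{large}), it vanishes in every depth $\beta'\le\beta$. Taking the tensor product over $i$, we find that
$$
U(\n_-^{\oplus m})\otimes_{U(\oplus_i\n_i)}Y\to V_\bmu(\z)
$$
is bijective in depth $\beta$. By Lagrange interpolation, evaluation at $\z$ takes the elements $f_\alpha\otimes t^a$, $a<d_\alpha$, to a basis of a complement of $\oplus_i\n_i$ in $\n_-^{\oplus m}$. The PBW theorem then identifies the left side with $C\otimes Y$.

The top terms of the elements $f_\alpha\otimes t^a$ ($a<d_\alpha$) and $f_\alpha(a)$ ($a\ge0$) form the standard basis of $\n_-[t]$. Order these elements with those of the first kind on the left. The ordered monomials of degree at most $d$ then form a basis of $U^{(\le d)}(\n_-[t])$. Hence $\F^{(\le d)}\subset\sum_lC^{(l)}Y^{(\le d-l)}$. The opposite inclusion is clear, and (\ref{split}) follows.
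\end{proof}

Each number $\dim Y^{(\le d)}_{\beta'}$ is the rank of a matrix whose entries are polynomials in $\z$. So it is never larger than its value at generic $\z$. By (\ref{split}), $\dim\F^{(\le d)}_\beta$ is a linear combination of these numbers with constant non-negative coefficients, and the coefficient of $\dim Y^{(\le d)}_\beta$ is 1. This gives

\begin{cor}\label{drop}
If $\dim Y^{(\le d)}_\beta$ is smaller at $\z$ than at generic points, then so is $\dim\F^{(\le d)}_\beta$.
\end{cor}

\section{Dependence on the evaluation points}

Let $\g=\sl_4$. The four positive roots which involve $\alpha_2$ are
$$
\theta_1=\alpha_1+\alpha_2,\quad\theta_2=\alpha_1+\alpha_2+\alpha_3,\quad\theta_3=\alpha_2+\alpha_3,\quad\theta_4=\alpha_2 .
$$
We read their indices in $\Z/4$. The root vectors $f_{\theta_e}$ commute with each other.

Fix $r,k\ge1$ and $\ell\ge4r$, and put
$$
\beta=r(\theta_1+\theta_2+\theta_3+\theta_4)=r(2\alpha_1+4\alpha_2+2\alpha_3).
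$$
Let $\bmu(r,k)$ be the following sequence of $4r+k$ weights. The choice was suggested by the monomial bases of \cite{FFL}.
$$
\begin{array}{c|c|c|c|c}
\text{type}&\text{copies}&\mu^{(i)}&J_i&\text{depths in }Y_i\\ \hline
1&r&\omega_1&\emptyset&0,\ \alpha_1,\ \theta_1,\ \theta_2\\
2&r&\omega_3&\emptyset&0,\ \alpha_3,\ \theta_2,\ \theta_3\\
3&r&\ell\omega_1+\omega_2&\{1\}&0,\ \theta_3,\ \theta_4\\
4&r&\omega_2+\ell\omega_3&\{3\}&0,\ \theta_4,\ \theta_1\\
*&k&\ell(\omega_1+\omega_2+\omega_3)&\{1,2,3\}&0
\end{array}
$$
Condition (\ref{large}) holds. The last column is read off from the vector representations of $\sl_4$ and $\sl_3$ and their duals. Its essential feature is that a factor of type $e$ admits exactly two of the four roots, namely $\theta_e$ and $\theta_{e+1}$.

Let $I_e$ be the set of factors of type $e$. A \emph{coloring} is a map $c:I_1\cup\dots\cup I_4\to\Z/4$ such that $c(i)\in\{e,e+1\}$ for $i\in I_e$. Its \emph{content} is $\kappa=(\kappa_1,\dots,\kappa_4)$, where $\kappa_e=|c^{-1}(e)|$. Let $\mathcal X_\kappa$ be the set of colorings of content $\kappa$.

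Let $\mathbf v_c$ be the vector obtained from $\mathbf v$ by replacing $v_i$ with
$$
Q_{\theta_{c(i)}}(z_i)\,f_{\theta_{c(i)}}v_i
$$
for each $i\in I_1\cup\dots\cup I_4$. The scalar is non-zero because $\theta_{c(i)}$ does not meet $J_i$. So the vectors $\mathbf v_c\in Y$ are linearly independent, and we may identify a function $\varphi$ on $\mathcal X_\kappa$ with $\sum_{c\in\mathcal X_\kappa}\varphi(c)\mathbf v_c$.

Define the power sums
$$
p_{e,a}(c)=\sum_{i:\ c(i)=e}z_i^a .
$$
Give $p_{e,a}$ the degree $a$, and let $A_j(\kappa)$ be the space of functions on $\mathcal X_\kappa$ spanned by products of power sums of total degree at most $j$. Like the ring $A_\mu$ in \cite{Ke}, this is a filtered ring of functions on a finite set.

\begin{lem}\label{color}
Let $D=4r(k+r)$. For $0\le j<k$,
$$
Y_\beta^{(\le D+j)}=\bigoplus_{\kappa:\ \sum_e\kappa_e\theta_e=\beta}A_j(\kappa).
$$
\end{lem}

\begin{proof}
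For a positive root $\alpha=n_1\alpha_1+n_2\alpha_2+n_3\alpha_3$, the table gives $d_\alpha=k+r(n_1+n_3)$. A product of $s$ elements $f_\alpha(a)$ of total depth $\beta$ therefore has degree $ks+4r^2+\sum a$.

The coefficient of $\alpha_2$ in $\beta$ is $4r$. So $s\ge4r$, with equality exactly when all the roots in the product are among the $\theta_e$. If $s>4r$, the degree is at least $D+k>D+j$. Thus $Y_\beta^{(\le D+j)}$ is spanned by the vectors
\begin{equation}\label{prod}
\prod_{e=1}^4\prod_{l=1}^{\kappa_e}f_{\theta_e}(a_{e,l})\ \mathbf v,
\end{equation}
where $\sum_e\kappa_e\theta_e=\beta$ and $\sum a_{e,l}\le j$.

Expand (\ref{prod}) by the Leibniz rule. By the last column of the table, a term vanishes if two operators act on the same factor, or if one acts on a factor of type $*$. So each of the other $4r$ factors receives exactly one operator, whose root must be $\theta_e$ or $\theta_{e+1}$ if the factor has type $e$. For any exponents $a_{e,l}$, the vector (\ref{prod}) is therefore the function
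\begin{equation}\label{monomial}
c\ \mapsto\ \prod_{e=1}^4\ \sum_{\sigma}\ \prod_{l=1}^{\kappa_e}z_{\sigma(l)}^{\,a_{e,l}}
\end{equation}
on $\mathcal X_\kappa$, where $\sigma$ runs over the bijections $\{1,\dots,\kappa_e\}\to c^{-1}(e)$. Up to non-zero constants, these are the products of monomial symmetric polynomials in four sets of variables. Since power sums generate the symmetric polynomials, those of degree at most $j$ span $A_j(\kappa)$.
\end{proof}

First take $r=1$, and let $z_e$ be the point of the factor of type $e$.

\begin{thm}\label{moduli}
Let $\bmu=\bmu(1,k)$, with $k\ge1$ and $\ell\ge4$. If $\F^*_\bmu(\z)\simeq\F^*_\bmu(\z')$ as $\sl_4[t]$-modules, then there are $a\neq0$ and $b$ such that $z'_e=az_e+b$ for $e=1,\dots,4$. In particular, there are five irreducible $\sl_4$-modules with infinitely many non-isomorphic fusion products.
\end{thm}

\begin{proof}
There are two colorings of content $(1,1,1,1)$, namely $e\mapsto e$ and $e\mapsto e+1$. By (\ref{monomial}), the element
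$$
\widetilde u_e=f_{\theta_e}(1)\prod_{e'\ne e}f_{\theta_{e'}}(0)
$$
sends $\mathbf v$ to the function with value $z_e$ on the first coloring and $z_{e-1}$ on the second. The top term $u_e\in U^{(D+1)}$ of $\widetilde u_e$ does not depend on $\z$.

By (\ref{ideal}), a combination $\sum_e\xi_eu_e$ lies in $I(\z)$ if and only if $\sum_e\xi_e\widetilde u_e\mathbf v\in\F^{(\le D)}$. This vector lies in $Y_\beta$. By Lemma \ref{reduce} and Lemma \ref{color} with $j=0$, it belongs to $\F^{(\le D)}$ exactly when the corresponding function is constant. Hence
$$
\sum_e\xi_eu_e\in I(\z)\quad\Longleftrightarrow\quad\sum_e\xi_e(z_e-z_{e-1})=0 .
$$
So $I(\z)$ determines the non-zero vector $(z_e-z_{e-1})_{e\in\Z/4}$ up to a scalar. The theorem now follows from Lemma \ref{ann}.
\end{proof}

To make the character vary, we take $r=2$. For $e=1,\dots,4$, let
$$
T_e(t)=\prod_{i\in I_e}(t-z_i),
$$
and let $\delta(\z)$ be the dimension of the span of these four quadratic polynomials.

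\begin{lem}\label{count}
For $r=2$, we have $\dim A_2(2,2,2,2)=9+\delta(\z)$.
\end{lem}

\begin{proof}
Encode a coloring by $s\in\{0,1\}^8$: for $i\in I_e$, put $s_i=0$ if $c(i)=e$, and $s_i=1$ if $c(i)=e+1$. Define the linear forms $y_{e,a}=\sum_{i\in I_e}s_iz_i^a$ on $\C^8$. Then
$$
p_{e,a}=y_{e-1,a}-y_{e,a}+\sum_{i\in I_e}z_i^a .
$$
Taking $a=0$ shows that $\mathcal X=\mathcal X_{(2,2,2,2)}$ is the intersection of $\{0,1\}^8$ with the five-dimensional space
$$
E=\{s\in\C^8:\ y_{1,0}=y_{2,0}=y_{3,0}=y_{4,0}\}.
$$
The set $\mathcal X$ contains the origin and the 16 points at which all $y_{e,0}=1$. These 16 points are the vertices of a four-dimensional cube. So $\mathcal X$ affinely spans $E$, and an affine function on $E$ is determined by its restriction to $\mathcal X$.

Let $L\subset E^*$ be the span of the differences $y_{e-1,a}-y_{e,a}$ for $a=1,2$. The space $A_2(2,2,2,2)$ is spanned by the constants, by $L$, and by the quadratic forms in the differences $y_{e-1,1}-y_{e,1}$.

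These quadratic forms are the expressions $\sum_{e,e'}\xi_{ee'}\,y_{e,1}\,y_{e',1}$, where $\xi$ is a symmetric $4\times4$ matrix with zero row sums. Such matrices form a space of dimension 6. On the cube, each $y_{e,1}$ takes two distinct values, independently of the others. For $e\ne e'$, the mixed second difference of the form in the directions $e,e'$ is therefore a non-zero multiple of $\xi_{ee'}$. If the form agrees on $\mathcal X$ with an affine function, then all off-diagonal entries of $\xi$ vanish, and hence $\xi=0$. It follows that
$$
\dim A_2(2,2,2,2)=1+\dim L+6 .
$$

It remains to compute $\dim L$. A vector $s\in\C^8$ lies in $E$ and is annihilated by $L$ exactly when the functional
$$
f\mapsto\sum_{i\in I_e}s_if(z_i)
$$
on polynomials of degree at most 2 is the same for all $e$. As $(s_i)_{i\in I_e}$ varies, this expression gives each functional vanishing on $T_e$ exactly once. So the annihilator of $L$ in $E$ is isomorphic to the space of functionals vanishing on $T_1,\dots,T_4$. That space has dimension $3-\delta(\z)$. Thus $\dim L=2+\delta(\z)$.
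\end{proof}

For generic points, $\delta(\z)=3$. If the two factors of type $e$ are placed at $\pm e$, for $e=1,2,3,4$, then $T_e=t^2-e^2$ and $\delta(\z)=2$. At such points $\dim A_2(2,2,2,2)$ drops from 12 to 11. For every other content $\kappa$, the dimension of $A_2(\kappa)$ is the rank of a matrix polynomial in $\z$, so it cannot exceed its generic value. When $k\ge3$, Lemma \ref{color} applies with $j=2$, and Corollary \ref{drop} gives

\begin{thm}\label{jump}
Let $\bmu=\bmu(2,k)$, with $k\ge3$ and $\ell\ge8$. At every $\z$ with $\delta(\z)=2$, the dimension of $\F_\beta^{(\le 8k+18)}$ is strictly smaller than at generic points. In particular, there are eleven irreducible $\sl_4$-modules for which the graded multiplicities $\ch_q\mathcal M_{\lambda,\bmu}(\z)$ in (\ref{decom}) are not all independent of $\z$.
\end{thm}

Both theorems hold for any simple $\g$ whose Dynkin diagram contains $A_3$ as a full subdiagram. Use the same weights and the same $\beta$ on that subdiagram, and add the remaining nodes to every $J_i$. Condition (\ref{large}) still holds, and neither $Y$ nor its filtration in depth $\beta$ changes.

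Finally, an affine change of all the points does not change a fusion product of graded cyclic modules. Indeed, a translation of $t$ preserves the filtration of $U$ and acts trivially on the associated graded algebra, while a dilation is absorbed by the grading. So a product of two factors is independent of its points, and hence so is any iteration of two-fold products. If fusion were associative, every fusion product would be independent of $\z$. We conclude:

\begin{cor}
Let $\g$ be of type $A_n$ with $n\ge3$, of type $B_n$, $C_n$ or $D_n$ with $n\ge4$, or of type $E$. Then both parts of \cite[Conjecture 1.8]{FL}, independence of the points and associativity, fail for fusion products of irreducible $\g$-modules.
\end{cor}

Our methods do not decide the conjecture for $\sl_3$, or for products of three or four irreducible modules.

\end{document}
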